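\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bX}{\mathbb{X}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\QK}{QK}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\conv}{conv}
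\newcommand{\eu}[2]{\langle #1,#2\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Horn's problem in quantum K-theory]{Horn's problem for the quantum K-theory of Grassmannians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which Schubert structure constants of the quantum K-theory ring of a Grassmannian are non-zero. Up to sign, each constant is the number of independent sections of an adjoint line bundle on a parabolic Quot scheme. We prove that this bundle has a section as soon as one of its powers does, and that this happens exactly when a system of Horn-type inequalities holds. The theorem takes the place of the saturation property, which is false in K-theory. For cylindrically strict partitions the inequalities are the quantum Horn inequalities together with a second, shifted copy of them. We deduce that the support of a quantum K-product has no gaps, and that the vanishing of a K-theoretic Littlewood--Richardson coefficient of $\Gr(k,n)$ can be decided in time polynomial in $n$.
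\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $X=\Gr(k,n)$ be the Grassmannian of $k$-planes in $\C^n$, and put $\ell=n-k$. The Schubert classes of $X$ are indexed by the partitions in the $k\times\ell$ rectangle, and they multiply by
\[ \sigma_\lambda\cdot\sigma_\mu=\sum_\nu c_{\lambda,\mu}^\nu\,\sigma_\nu . \]
One may ask how to compute the numbers $c_{\lambda,\mu}^\nu$, and one may ask when they are non-zero. The second question is Horn's problem. By the work of Klyachko \cite{Kly} and of Knutson and Tao \cite{KT}, the answer is a list of linear inequalities indexed by the non-zero structure constants of smaller Grassmannians. The decisive step is the saturation theorem: $c_{N\lambda,N\mu}^{N\nu}\ne0$ implies $c_{\lambda,\mu}^\nu\neq0$. It also gives a polynomial time test for vanishing \cite{DM,MNS}. These results were extended to equivariant cohomology in \cite{AnRY,AdRY}, and the inequalities and saturation were extended to quantum cohomology in \cite{AW,Bel08}.

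\subsection{Quantum K-theory}
We study the same question in the quantum K-theory ring $\QK(X)$ of Givental and Lee \cite{Giv,Lee}. It has a basis of Schubert classes $\cO_\lambda$ over $\Z[\![q]\!]$, and
\[ \cO_\lambda\star\cO_\mu=\sum_{\nu,\;d\ge0}C_{\lambda,\mu}^{\nu,d}\,q^d\,\cO_\nu . \]
The constant $C_{\lambda,\mu}^{\nu,d}$ is zero unless
\[ e:=|\nu|+nd-|\lambda|-|\mu| \]
is non-negative. It is a Gromov--Witten invariant if $e=0$, and a structure constant of the Grothendieck ring $K(X)$ if $d=0$. Buch, Chaput, Mihalcea and Perrin \cite{BCMP22} proved that $(-1)^eC_{\lambda,\mu}^{\nu,d}\geq0$, and they found the powers of $q$ which occur in a product. Buch \cite{Buch} gave a tableau rule for $d=0$. Positive formulae for products with special classes appear in \cite{BM,Ham,FGLX}. Gorbounov, Korff and Mihalcea \cite{GKM} recently expressed all the constants, even equivariantly, through partition functions of a lattice model. Their formulae involve cancellations, so they do not display which constants survive.

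To our knowledge Horn's problem has been open for $e>0$, already when $d=0$. The obstacle is that saturation fails. As Buch \cite{Buch} observed,
\begin{equation}\label{E:buch}
C_{(1),(1)}^{(2,1),0}=-1,\qquad\text{while}\qquad C_{(2),(2)}^{(4,2),0}=0 .
\end{equation}
Adve, Robichaux and Yong \cite{AdRY} raised the question of how hard it is to decide vanishing in K-theory.

\subsection{Main goals of this article}
We have two aims:

(I) Give necessary and sufficient inequalities for $C_{\lambda,\mu}^{\nu,d}\neq0$, for all $\lambda,\mu,\nu$ and $d$.

(II) Find the statement which replaces saturation, and use it to decide vanishing efficiently in $K(X)$.

We work non-equivariantly. Transposing partitions identifies the rings of $\Gr(k,n)$ and $\Gr(\ell,n)$, so \emph{we assume throughout that $1\le k\le\ell$}.

\subsection{Main technique: adjoint bundles on parabolic Quot schemes}
The rational curves of degree $d$ through three general Schubert varieties have a smooth compactification $Y$, of dimension $e$. Its points are exact sequences $0\to V\to R\to Q\to0$ of parabolic sheaves on $\bP^1$, with $R$ fixed. If $H$ is the Pl\"ucker line bundle on $Y$, then
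\begin{equation}\label{E:adjoint-intro}
(-1)^e\,C_{\lambda,\mu}^{\nu,d}=\dim H^0(Y,\omega_Y\otimes H).
\end{equation}
This formula combines known ideas. Quot schemes entered quantum cohomology through Bertram \cite{Ber} and quantum K-theory through Sinha and Zhang \cite{SZ}, and the explanation of signs by a vanishing theorem is due to Brion \cite{Bri}.

The new part is the analysis of the right hand side. Determinants built from $V$, and determinants built from $Q$, give sections of line bundles on $Y$. We try to obtain a section of $\omega_Y\otimes H$ as a product of one determinant of each kind. This leads to a linear program with a parameter, modelled on the minimal model program with scaling \cite{BCHM}. We prove that there are only two outcomes. Either the program has an integral solution, which yields a section, or $Y$ is swept out by Grassmannians on which $\omega_Y\otimes H$ is negative. Our basic tool is Schofield's theory of general representations \cite{Sch,CB}, which Derksen and Weyman \cite{DW} used to prove the classical saturation theorem. Belkale's proofs \cite{Bel06,Bel08} are close to it in spirit.

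\subsection{Statement of results}
Following Postnikov \cite{Pos}, extend a partition $\lambda$ to a sequence $\lambda[0]$ indexed by $\Z$, with $\lambda[0]_{i+k}=\lambda[0]_i-\ell$. Set $\lambda[d]_i=\lambda[0]_{i-d}+d$. We record $(\lambda,\mu,\nu,d)$ by the three sequences
\begin{equation}\label{E:loops}
\lambda^1=\lambda[0],\qquad\lambda^2=\mu[0],\qquad\lambda^3_i=\ell-\nu[d]_{k+1-i}.
\end{equation}
Let $\Lambda$ be the lattice of integer tuples $x=(r_x,D_x,(x^j_i))$, where $1\le j\le3$, $1\le i\le k$, and $\sum_ix^j_i=r_x$ for each $j$. We write $\rk x=r_x$, and we equip $\Lambda$ with the bilinear form
\begin{equation}\label{E:euler}
\eu xy=r_xr_y+r_xD_y-r_yD_x-\sum_{j=1}^3\sum_{i<i'}x^j_i\,y^j_{i'} .
\end{equation}
Elements of $\Lambda$ are classes of parabolic sheaves: the entries are the rank, the degree, and the types of three flags. The classes of $V$ and $Q$ are
\begin{equation}\label{E:ab}
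\alpha=\bigl(k,\,0,\,(1)\bigr),\qquad
\beta=\bigl(\ell,\,-\lambda^1_k-\lambda^2_k-\lambda^3_k,\,(\lambda^j_{i-1}-\lambda^j_i)\bigr).
\end{equation}
A {\bf subclass}, or {\bf quotient class}, of $a\in\Lambda$ is the class of a subsheaf, or quotient sheaf, of a very general sheaf of class $a$. To find those of $\alpha$ and $\beta$ is a cohomological problem about subspaces of $\C^k$ and of $\C^\ell$; see \S\ref{sec:general}. Our main result is the following.

\begin{thm}[cf.\ Theorem~\ref{thm:main}]\label{thm:main-intro}
For all $\lambda,\mu,\nu,d$ the following are equivalent:
\begin{enumerate}
\item[(a)] $C_{\lambda,\mu}^{\nu,d}\neq0$.
\item[(b)] Some positive power of $\omega_Y\otimes H$ has a non-zero section.
\item[(c)] The following two families of inequalities hold:
\begin{enumerate}
\item[(H1)] $\eu x\beta\ge0$ for every subclass $x$ of $\alpha$;
\item[(H2)] $\eu\alpha\gamma+\eu\gamma\beta\le\rk\gamma$ for every $\gamma$ which is both a sum of quotient classes of $\alpha$ and a sum of subclasses of $\beta$.
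\end{enumerate}
\end{enumerate}
\end{thm}

The equivalence of (a) and (b) is the promised substitute for saturation. Condition (H1) says that $Y$ is non-empty, and (H2) is a finite linear program.

The inequalities can be made very explicit. For an $r$-element subset $I\subset\{1,\dots,k\}$, let $\sigma_I\in H^*(\Gr(r,k))$ be the class of the locus $\dim(E\cap\C^i)\ge\#\{a\in I:a\le i\}$, $1\le i\le k$. Let $\cH_r$ be the set of $(I^1,I^2,I^3,D)$ for which the Gromov--Witten invariant $\langle\sigma_{I^1},\sigma_{I^2},\sigma_{I^3}\rangle_D$ is non-zero.

\begin{thm}[cf.\ \S\ref{sec:explicit}]\label{thm:strict}
If $C_{\lambda,\mu}^{\nu,d}\neq0$, then for all $1\le r\le k$ and $(I^1,I^2,I^3,D)\in\cH_r$,
\begin{align}
\sum_{j=1}^3\sum_{i\in I^j}\lambda^j_i&\le\ell\,(r+D),\label{E:horn1}\\
\sum_{j=1}^3\sum_{i\in I^j}\lambda^j_{k+1-i}&\ge\ell\,(r-D)-\binom r2.\label{E:horn2}
\end{align}
If the sequences $\lambda^1,\lambda^2,\lambda^3$ are strictly decreasing, then these inequalities are also sufficient.
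\end{thm}

The inequalities \eqref{E:horn1} are the quantum Horn inequalities of \cite{AW,Bel08}. For $r=k$ the two families read $0\le e\le\binom k2$. The constant term in \eqref{E:horn2} explains why scaling does not preserve non-vanishing.

\begin{example}
In $\Gr(2,4)$ take $\lambda=\mu=(1,0)$, $\nu=(2,1)$ and $d=0$. All three sequences extend $(1,0)$, so they are strictly decreasing. The set $\cH_1$ consists of $(\{1\},\{1\},\{1\},1)$ and the permutations of $(\{1\},\{2\},\{2\})$ with $D=0$. All inequalities hold, so the constant is non-zero. After doubling the partitions we have $e=2>\binom22$, and the constant is zero. This recovers the non-vanishing and the vanishing in \eqref{E:buch}.
\end{example}

\begin{example}
Strictness cannot be dropped from Theorem~\ref{thm:strict}. In $\Gr(3,9)$ take $\lambda=(4,2,0)$, $\mu=(3,0,0)$, $\nu=(6,4,2)$ and $d=0$. The inequalities \eqref{E:horn1} and \eqref{E:horn2} hold, but the constant is zero by Lenart's Pieri rule \cite{Len}. Condition (H2) detects this. The class $\gamma$ of rank $3$, degree $0$ and flag types $(1,1,1),(1,2,0),(1,1,1)$ is the sum of $\alpha$ and a simple torsion quotient of $\alpha$. It is a subclass of $\beta$, because $\sigma_{(2,1)}^2\sigma_{(1)}\neq0$ on $\Gr(3,6)$. Finally $\eu\alpha\gamma+\eu\gamma\beta=4>3$.
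\end{example}

We give two applications. The first says that a product has no gaps.

\begin{cor}[cf.\ \S\ref{sec:gaps}]\label{cor:gaps}
Suppose $\nu'[d']\le\nu[d]\le\nu''[d'']$ entrywise. If $q^{d'}\cO_{\nu'}$ and $q^{d''}\cO_{\nu''}$ occur in $\cO_\lambda\star\cO_\mu$, then so does $q^d\cO_\nu$.
\end{cor}

\begin{thm}[cf.\ \S\ref{sec:P}]\label{thm:P}
There is a deterministic algorithm which decides, in time polynomial in $n$, whether a given Schubert structure constant of $K(\Gr(k,n))$ is zero.
\end{thm}

This answers the question of \cite{AdRY} when Schubert classes are given as $01$ words, that is, when partitions are written in unary. We make no claim about the running time for binary input or for $d>0$.

\section{Preliminaries}
\subsection{Notation and conventions}
We work over $\C$. ``Very general'' means outside a countable union of proper closed subsets. We write $\Ext$ for $\Ext^1$, and $\hom$, $\ext$ for dimensions.

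A {\bf cylindric loop} is a weakly decreasing sequence $(\rho_i)_{i\in\Z}$ with $\rho_{i+k}=\rho_i-\ell$. Each loop equals $\nu[d]$ for a unique partition $\nu$ in the rectangle and a unique $d\in\Z$. We order loops entrywise.

As in \cite{GKM}, $\cO_\lambda$ is the class of a Schubert variety of codimension $|\lambda|$, and $\cO^\nu$ is the class of one of dimension $|\nu|$. The quantum K-pairing satisfies
\[ (\!(a\star b,c)\!)=\sum_{d\ge0}q^d\langle a,b,c\rangle_d,\qquad
(\!(\cO_\kappa,\cO^\nu)\!)=\sum_{d\,:\ \kappa[0]\le\nu[d]}q^d , \]
where $\langle a,b,c\rangle_d$ is the K-theoretic Gromov--Witten invariant; see \cite{BM,BCLM} or \cite[\S3.3]{GKM}. Therefore
\begin{equation}\label{E:zeta}
\langle\cO_\lambda,\cO_\mu,\cO^\nu\rangle_d=\sum_{\kappa[d']\le\nu[d]}C_{\lambda,\mu}^{\kappa,d'}.
\end{equation}
Both sides are taken to be zero for $d<0$.

\subsection{Parabolic sheaves}
Let $\bX$ be the projective line with three orbifold points $p_1,p_2,p_3$ of order $k$. A {\bf sheaf} means a coherent sheaf on $\bX$. We recall some facts from \cite{GL}. A vector bundle on $\bX$ is a vector bundle $E$ on $\bP^1$ together with a chain of lattices
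\[ E(-p_j)=E^j_0\subset E^j_1\subset\dots\subset E^j_k=E \]
at each $p_j$. The chains are extended by $E^j_{i+k}=E^j_i(p_j)$, and morphisms preserve them. Shifting the indices of a chain is an autoequivalence. The category of sheaves is noetherian and hereditary, and it has a tilting bundle. Subsheaves of bundles are bundles.

The Grothendieck group is $\Lambda$. The class of a bundle $E$ consists of its rank, its degree, and the lengths of the quotients $E^j_i/E^j_{i-1}$. The Euler form $\hom-\ext$ is \eqref{E:euler}, and it is unimodular. We often write a sheaf in place of its class. A class of positive rank is the class of a bundle exactly when all $x^j_i\ge0$.

The simple sheaves are the skyscrapers at ordinary points, of class $\delta=(0,1,(0))$, and sheaves $S^j_i$ at $p_j$, for $i\in\Z/k$. We have $\sum_iS^j_i=\delta$ and
\begin{equation}\label{E:simples}
\eu x{S^j_i}=x^j_i,\qquad\eu{S^j_i}x=-x^j_{i+1},\qquad\eu x\delta=\rk x=-\eu\delta x .
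\end{equation}
Every simple sheaf is a quotient of every bundle of class $\alpha$, and $\eu\alpha\cdot$ is positive on non-zero torsion sheaves. A direct calculation gives
\begin{equation}\label{E:xbeta}
\eu x\beta=\ell\,(r_x-D_x)-\sum_{j,i}x^j_i\lambda^j_i,\qquad\eu\alpha\beta=e .
\end{equation}
A {\bf brick} is a sheaf $B$ with $\End B=\C$. Thus $\eu BB\le1$, with equality exactly when $\Ext(B,B)=0$.

\subsection{General sheaves}\label{sec:general}
The results of this subsection are due to Schofield \cite{Sch} for quivers. We include the proofs for sheaves.

The stack $\cM_a$ of sheaves of class $a$ is smooth of dimension $-\eu aa$. It is also irreducible. Indeed, for a sufficiently negative twist $T$ of the tilting bundle, any two sheaves of class $a$ are cokernels of injections $T^1\to T^0$ between sums of summands of $T$. These summands give a basis of $\Lambda$, so we may use the same $T^1$ and $T^0$ for both sheaves. We write $\hom(a,b)$ and $\ext(a,b)$ for the generic values on $\cM_a\times\cM_b$.

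Let $\cE_{a,b}$ be the stack of sequences $0\to E\to G\to F\to0$ with $[E]=a$ and $[F]=b$. It is a vector bundle stack of relative dimension $-\eu ba$ over $\cM_a\times\cM_b$, hence smooth and irreducible. The map $\cE_{a,b}\to\cM_{a+b}$ is proper, and its fibres are Quot schemes. On tangent spaces it has kernel $\Hom(E,F)$ and cokernel $\Ext(E,F)$. By generic smoothness, $a$ is a subclass of $a+b$ if and only if $\ext(a,b)=0$. In that case \emph{every} sheaf of class $a+b$ has a subsheaf of class $a$.

\begin{lemma}\label{lem:schofield}
Let $a$ and $b$ be classes of sheaves.
\begin{enumerate}
\item[(i)] $\hom(a,b)$ is the maximum of $\eu az$ over the subclasses $z$ of $b$.
\item[(ii)] If $b$ is the class of a bundle, then $\hom(a,b)$ is the maximum of $\eu xb$ over the quotient classes $x$ of $a$.
\end{enumerate}
\end{lemma}

\begin{proof}
The inequalities $\ge$ are clear. Suppose $\hom(a,b)>0$, and let $c\neq0$ be the class of the image of a general map between general sheaves. Then $c$ is a quotient class of $a$ and a subclass of $b$. The stack of maps with image of class $c$ is $\cE_{a-c,c}\times_{\cM_c}\cE_{c,b-c}$. It is irreducible of dimension
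\[ \dim\cM_a+\dim\cM_b+\eu ab-\eu{a-c}{b-c}. \]
This must equal $\dim\cM_a+\dim\cM_b+\hom(a,b)$, so $\ext(a,b)=-\eu{a-c}{b-c}$. Since the category is hereditary,
\[ \ext(a,b)\ge\ext(a,b-c)\ge\ext(a-c,b-c)\ge-\eu{a-c}{b-c}. \]
Hence $\ext(a,b)=\ext(a,b-c)$, and in the same way $\ext(a,b)=\ext(a-c,b)$.

For (i), replace $b$ by $b-c$ and repeat until the generic $\hom$ is zero. This terminates, because it produces an increasing chain of subsheaves of a sheaf of class $b$. At the end $\ext(a,b)=-\eu a{b-z}$ for a subclass $z$ of $b$, which gives (i). For (ii), replace $a$ by $a-c$ instead. This terminates because $\rk c>0$ at each step.
\end{proof}

The subsheaves of a bundle have finitely many ranks and flag types, and their degrees are bounded above. So we may fix a finite set $\cX$ of quotient classes of $\alpha$, and a finite set $\cZ$ of subclasses of $\beta$, such that
\[ \{\text{quotient classes of }\alpha\}\subset\cX+\Z_{\ge0}\delta,\qquad
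\{\text{subclasses of }\beta\}\subset\cZ-\Z_{\ge0}\delta . \]
Note that $0\in\cX$, that $\delta$ is a quotient class of $\alpha$, and that $z-\delta$ is a subclass of $\beta$ whenever $z\ne0$ is one. We define two rational polyhedral cones of real linear functionals on $\Lambda$:
\[ \cC_\alpha=\{\phi:\phi\le0\text{ on quotient classes of }\alpha\},\qquad
\cC_\beta=\{\phi:\phi\le0\text{ on subclasses of }\beta\}. \]
The functional which governs our problem is
\begin{equation}\label{E:theta}
\theta(x)=\eu x\beta+\eu\alpha x-\rk x .
\end{equation}

\begin{lemma}\label{lem:farkas}
Condition {\rm(H1)} holds if and only if $\ext(\alpha,\beta)=0$. Condition {\rm(H2)} holds if and only if $\theta\in\cC_\alpha+\cC_\beta$.
\end{lemma}

\begin{proof}
The first claim is Lemma~\ref{lem:schofield}(ii). By the Farkas lemma, $\theta\in\cC_\alpha+\cC_\beta$ exactly when $\theta\le0$ on the intersection of the cones generated by $\cX\cup\{\delta\}$ and by $\cZ\cup\{-\delta\}$. A non-zero point of this intersection has positive rank. If it is rational, then one of its multiples is both a sum of quotient classes and a sum of subclasses.
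\end{proof}

\section{From Quot schemes to structure constants}
\subsection{The Quot scheme}
Choose very general complete flags $F^j_\bullet$ in the fibres of $\cO^n_{\bP^1}$ at the points $p_j$. For $0\le m\le n$ let $L^j_m$ be the lattice of germs of sections $s$ at $p_j$ with $s(p_j)\in F^j_m$. Extend this by $L^j_{m+n}=L^j_m(p_j)$. Put $m^j_i=\ell+i-\lambda^j_i$, and let $R$ be the bundle on $\bX$ with chains $R^j_i=L^j_{m^j_i}$. Its class is $\alpha+\beta$.

The map $(F^1_\bullet,F^2_\bullet,F^3_\bullet)\mapsto R$ to $\cM_{\alpha+\beta}$ is smooth, and its non-empty fibres are irreducible. Indeed, a point of a fibre is a refinement of the chains of $R$ to complete chains, together with a trivialization of the resulting bundle of degree $0$. In particular $R$ is very general.

Let $Y$ be the projective scheme of subsheaves $V\subset R$ of class $\alpha$. We write $Q=R/V$, and $\cV,\cQ$ for the universal sheaves. Put $H=\det\cV_p^{-1}$, where $p$ is an ordinary point. Up to isomorphism $H$ does not depend on $p$.

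By \S\ref{sec:general}, $Y$ is non-empty exactly when (H1) holds. In that case $Y$ is smooth of pure dimension $e$, and $\Ext(V,Q)=0$ at every point. A very general point of any component of $Y$ gives a very general pair $(V,Q)\in\cM_\alpha\times\cM_\beta$.

\begin{lemma}\label{lem:GW}
We have $\chi(Y,\cO_Y)=\langle\cO_\lambda,\cO_\mu,\cO^\nu\rangle_d$. The bundle $H$ is globally generated, and it is big on each component of $Y$.
\end{lemma}

\begin{proof}
Shift the indices of the third chain by $d$. A point of $Y$ then becomes a subsheaf $V^\circ\subset\cO^n_{\bP^1}$ of rank $k$ and degree $-d$, with a complete flag in each fibre $V^\circ_{p_j}$. The $i$-th step of this flag must map into $F^1_{\ell+i-\lambda_i}$, $F^2_{\ell+i-\mu_i}$ or $F^3_{i+\nu_{k+1-i}}$, respectively. So $Y$ is empty for $d<0$.

Let $d\geq0$. As the flags $F^j_\bullet$ vary, the schemes $Y$ form an irreducible family, because $\cE_{\alpha,\beta}$ is irreducible. Hence $Y$ has a dense open subset on which $V^\circ$ is a subbundle and its three fibres lie in the open Schubert cells. This subset parametrizes the maps $\bP^1\to X$ of degree $d$ which send the $p_j$ to these cells.

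By Kleiman transversality the same set is dense in the Gromov--Witten variety $\mathrm{GW}\subset\overline{\cM}_{0,3}(X,d)$ of the three general Schubert varieties. This variety has rational singularities, and $\chi(\cO_{\mathrm{GW}})$ is the K-theoretic Gromov--Witten invariant \cite{BM,BCMP13}. The first claim follows from the birational invariance of $\chi(\cO)$.

The Pl\"ucker coordinates of $V_p\to R_p$ are sections of $H$. At a given point of $Y$ they all vanish for only a bounded number of $p$. So the coordinates at sufficiently many points $p$ generate $H$. They also separate the maps $\bP^1\to X$ above.
\end{proof}

\subsection{The adjoint formula}
\begin{thm}\label{thm:adjoint}
$C_{\lambda,\mu}^{\nu,d}=\chi(Y,H^{-1})=(-1)^e\dim H^0(Y,\omega_Y\otimes H)$.
\end{thm}

\begin{proof}
The second equality follows from Lemma~\ref{lem:GW}, Kawamata--Viehweg vanishing and Serre duality.

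For the first one we work at $p_3$ and drop the superscript. Thus $m_i=\nu[d]_{k+1-i}+i$. For $i\in\Z/k$, the map $V_i/V_{i-1}\to L_{m_i}/L_{m_i-1}$ is a section of $(\cV_i/\cV_{i-1})^{-1}$. The product of these $k$ line bundles is $H$. For $I\subset\Z/k$ let $Y_I$ be the common zero scheme of the sections indexed by $I$. It is the Quot scheme attached to the sequence $m-1_I$. So it is smooth of dimension $e-|I|$, or empty, and the Koszul complexes give
\begin{equation}\label{E:koszul}
\chi(Y,H^{-1})=\sum_{I\subset\Z/k}(-1)^{|I|}\chi(\cO_{Y_I}).
\end{equation}

Call $i$ a corner if $m_i-m_{i-1}\ge2$. There is a corner because $n>k$. The corners divide $\Z/k$ into intervals, each of which begins with a corner. Suppose that $i\in I$ is not a corner and that $i-1\notin I$. On $Y_I$ the lattice $V_{i-1}$ can then be chosen freely between $V_{i-2}$ and $V_i$. Hence $Y_I$ is a $\bP^1$-bundle, and $Y_{I\cup\{i-1\}}$ is cut out by a section of a relative $\cO(1)$. It follows that $\chi(\cO_{Y_I})=\chi(\cO_{Y_{I\cup\{i-1\}}})$.

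If $I$ contains a non-corner, take the first interval in which it does, and let $i$ be the last element of $I$ in that interval. Adding or removing $i-1$ is a sign-reversing involution. So only sets of corners contribute to \eqref{E:koszul}. For such a set, $m-1_I$ corresponds to the loop obtained by removing the corners in $I$ from $\nu[d]$. Now apply Lemma~\ref{lem:GW} and \eqref{E:zeta} to each term. Every loop strictly below $\nu[d]$ lies below a loop obtained by removing one corner. By inclusion and exclusion, the sum is $C_{\lambda,\mu}^{\nu,d}$.
\end{proof}

The alternating sum in this proof matches Summers' description of the dual Schubert basis \cite{Sum}.

\section{Sections and obstructions}
\subsection{Determinantal sections}
Since $\bX$ has a full exceptional collection, we can write $[\cV]=\sum_sa_s\boxtimes\xi_s$, where $(a_s)$ is a basis of $\Lambda$ and $\xi_s\in K(Y)$. For an integral functional $\phi$ on $\Lambda$ put $\cL(\phi)=\bigotimes_s(\det\xi_s)^{\phi(a_s)}$. We have $[\cQ]=[R]-[\cV]$ and $T_Y=\RHom(\cV,\cQ)$. Taking determinants gives, for fixed sheaves $W$ and $U$,
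\begin{gather*}
\det\RHom(\cV,W)^{-1}=\cL(\eu\cdot W),\qquad\det\RHom(U,\cQ)^{-1}=\cL(\eu U\cdot),\\
H=\cL(-\rk),\qquad\omega_Y\otimes H=\cL(\theta).
\end{gather*}

\begin{prop}\label{prop:sections}
Let $\phi$ be an integral functional in $\cC_\alpha$ or in $\cC_\beta$. Then $\cL(\phi)$ has a section which does not vanish at a given very general point of $Y$.
\end{prop}

\begin{proof}
Let $(V,Q)$ be the point. Suppose first that $\phi\in\cC_\alpha$, and write $\phi=\eu\cdot w$. All simple sheaves are quotients of $V$, so \eqref{E:simples} shows that all $w^j_i\ge0$. If $\rk w=0$, then $w=m\delta$, and $\phi(\alpha)\le0$ gives $m\le0$. In this case $\cL(\phi)=H^{-m}$ is globally generated.

If $\rk w>0$, then $w$ is the class of a bundle. By Lemma~\ref{lem:schofield}(ii) there is a sheaf $W$ of this class with $\Hom(V,W)=0$. The map $\Ext(R,W)\to\Ext(V,W)$ is onto. Choose a subspace $M\subset\Ext(R,W)$ which maps isomorphically. The cone of $M\otimes\cO_Y[-1]\to\RHom(\cV,W)$ is perfect of amplitude $[0,1]$, and it is acyclic at our point. Its determinant is the required section.

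Suppose now that $\phi=\eu u\cdot\in\cC_\beta$. We claim that $u$ is the class of a sheaf. Evaluating $\phi$ on $z-m\delta$ for large $m$ gives $\rk u\ge0$. If $\rk u>0$, then $u$ is the class of a direct sum of very negative line bundles and a torsion sheaf. If $\rk u=0$, write $u=m\delta+\sum c^j_iS^j_i$ with $\min_ic^j_i=0$ for each $j$. The bundle $Q$ contains line bundles of every flag type. By \eqref{E:simples}, $\phi$ takes the value $-m$ on one of them, so $m\ge0$. This proves the claim.

By Lemma~\ref{lem:schofield}(i) there is a sheaf $U$ of class $u$ with $\Hom(U,Q)=0$. We conclude as before, using the surjection $\Ext(U,R)\to\Ext(U,Q)$.
\end{proof}

\subsection{Obstructions}
\begin{defn}\label{def:obs}
An {\bf obstruction} for $(V,Q)$ consists of a brick $B$ and an integer $b\geq1$, with $b=1$ or $\Ext(B,B)=0$, together with one of the following:
\begin{enumerate}
\item[(L)] a map $V\to B^b$ such that $\Hom(B^b,Q)\to\Hom(V,Q)$ is injective and non-zero, where $\eu B\beta+b\eu BB>\rk B$;
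\item[(R)] a map $B^b\to Q$ such that $\Hom(V,B^b)\to\Hom(V,Q)$ is injective and non-zero, where $\eu\alpha B+b\eu BB>\rk B$.
\end{enumerate}
\end{defn}

\begin{prop}\label{prop:obs}
Suppose that $(\omega_Y\otimes H)^m$, with $m\geq1$, has a non-zero section on a component $Y_0$ of $Y$. Then a very general point of $Y_0$ has no obstruction.
\end{prop}

\begin{proof}
We begin with a standard fact. Let $G'$ be a smooth irreducible projective variety. Let $G'\to Y_0$ be generically finite onto its image, and suppose the image contains a very general point. Then $(\omega_{G'}\otimes H)^m$ has a non-zero section. Indeed, such morphisms form countably many irreducible families, and we may discard the families which do not dominate $Y_0$. In a dominating family, cut down the base so that the total space is generically finite over $Y_0$. The given section pulls back to the total space and restricts to a non-zero section on a general member. Semicontinuity then covers all members.

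Suppose that a very general point $(V,Q)$ has an obstruction of type (L), and put $r=\rk B$. We have $r\ge1$, because $B$ has a non-zero map to the bundle $Q$. Push out the extension $R$ along $V\to B^b$. This gives a sequence $0\to B^b\to R'\to Q\to0$ and a map $R\to R'$. The space $M=\Hom(B,R')$ contains $\Hom(B,B^b)=\C^b$, and
\[ \dim M\ge\eu B{R'}>r . \]
We also have $\dim M>b$. For $b=1$ this follows from $r\geq1$. If $\Ext(B,B)=0$, it follows from $M/\C^b=\Hom(B,Q)$.

Let $G=\Gr(b,M)$, with tautological subbundle $\cU$. On a neighbourhood $G^\circ$ of the point $\C^b$, the map $B\otimes\cU\to R'$ is injective and $R$ surjects onto its cokernel. This defines a morphism $G^\circ\to Y_0$ which sends $\C^b$ to $(V,Q)$. Up to sign, its derivative at that point is the injection
\[ \Hom(\C^b,M/\C^b)\subset\Hom(B^b,Q)\longrightarrow\Hom(V,Q). \]
On $G^\circ$ the bundle $H$ pulls back to $\cO_G(r)$. For a general point $p$, the Pl\"ucker coordinates at $p$ become maximal minors of $R_p\oplus(B_p\otimes\cU)\to R'_p$ which use all the columns from the second summand. They therefore extend to regular sections of $\cO_G(r)$.

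Let $\pi:G'\to G$ resolve the rational map to $Y_0$. For general $p$, the Pl\"ucker coordinates at $p$ generate $H$ at the generic point of each divisor in the complement of $G^\circ$. So the identification on $G^\circ$ extends to an injection $H|_{G'}\to\pi^*\cO_G(r)$. Since $\omega_G=\cO_G(-\dim M)$, we get
\[ h^0\bigl(G',(\omega_{G'}\otimes H)^m\bigr)\le h^0\bigl(G,\cO_G(m(r-\dim M))\bigr)=0 . \]
This contradicts the first paragraph.

For type (R), pull back the extension to get $0\to V\to R'\to B^b\to0$ and a map $R'\to R$. Put $M=\Hom(R',B)$. Again $r\geq1$ and $\dim M>\max(b,r)$. Near the point $\C^b\in G=\Gr(b,M)$, the kernels of the maps $R'\to B\otimes\cU^*$ embed in $R$. The resulting morphism to $Y_0$ has injective derivative, and the rest of the argument is unchanged.
\end{proof}

\section{Decomposing the adjoint weight}\label{sec:decomp}
This section contains the main step of the paper.

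\begin{thm}\label{thm:dichotomy}
Let $V$ and $Q$ be very general bundles of classes $\alpha$ and $\beta$. If $(V,Q)$ has no obstruction, then $\theta=\theta_1+\theta_2$ for some \emph{integral} functionals $\theta_1\in\cC_\alpha$ and $\theta_2\in\cC_\beta$.
\end{thm}

\subsection{A linear program}
Consider the rational polyhedra
\[ P=\conv(\cX)+\R_{\ge0}\delta,\qquad K=\{u\in P:\eu uz\le0\text{ for all }z\in\cZ\}. \]
The rank is non-negative on $P$, so $\eu u\cdot\in\cC_\beta$ for all $u\in K$. The recession cone of $K$ is $\R_{\geq0}\delta$.

Let $u_1,\dots,u_s$ be the vertices of $K$. Choose $N\geq1$ such that each $Nu_j$ is a sum of $N$ elements of $\cX$ and a non-negative integer multiple of $\delta$. Fix a very general sheaf $U_j$ of class $Nu_j$. Then
\begin{equation}\label{E:Uj}
\text{every quotient $E$ of $U_j$ satisfies}\quad\Hom(E,Q)=0\quad\text{and}\quad[E]\in NK .
\end{equation}
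The first property comes from Lemma~\ref{lem:schofield}(i), and it gives $\eu Ez\le0$ for $z\in\cZ$. Moreover $[E]$ is the class of a quotient of every sheaf of class $Nu_j$. One such sheaf is a direct sum of $N$ quotients of $V$ and some skyscrapers at ordinary points. Hence $[E]\in NP$.

Fix a real functional $A$ which is positive on $P\smallsetminus\{0\}$ and injective on $\Lambda$. For example, take a small generic perturbation of $\eu\alpha\cdot+c\rk$ with $c\gg0$. Call $(t,u)\in\R_{\ge0}\times K$ {\bf feasible} if
\[ \psi:=\theta-tA-\eu u\cdot\quad\text{is non-positive on }\cX . \]
Because $k\le\ell$, we have
\[ \psi(\delta)=k-\ell-tA(\delta)-\rk u\le0, \]
with strict inequality for $t>0$. So $\psi\in\cC_\alpha$ for every feasible pair. The feasible values of $t$ form an interval $[t_0,\infty)$. We will show that $t_0=0$ gives the integral decomposition, and that $t_0>0$ gives an obstruction.

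\subsection{Semistable sheaves}\label{sec:ss}
Call a functional $\phi$ {\bf admissible} if $\phi\le0$ on $P$ and $\phi(\delta)<0$. The face $P^\phi=P\cap\ker\phi$ is then the convex hull of $\cX\cap\ker\phi$. A sheaf $E$ is $\phi$-semistable if $\phi(E)=0$ and $\phi\le0$ on all quotients of $E$. Semistable sheaves are closed under kernels, cokernels and extensions \cite{King}. Let $\cW(\phi)$ be the abelian category of those which have finite length as semistable sheaves. Its simple objects are bricks, and there are no non-zero maps between non-isomorphic ones.

Let $E$ be $V$ or one of the $U_j$. The quotients of $E$ on which $\phi$ vanishes are semistable. Their classes lie in the bounded set $NP^\phi$, so there are finitely many of them. If $E/E_1$ and $E/E_2$ are such quotients, then so is $E/(E_1\cap E_2)$. Hence there is a largest one, $E''=E/E'$, and it belongs to $\cW(\phi)$. The functional $\phi$ is negative on all non-zero quotients of $E'$, and non-negative on all subsheaves of semistable sheaves. Therefore
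\begin{equation}\label{E:HN}
\Hom(E',F)=0\qquad\text{for all }F\in\cW(\phi).
\end{equation}

\subsection{The structure of an optimal solution}\label{sec:optimal}
Fix $t>0$ with $t\ge t_0$. Among the $u$ for which $(t,u)$ is feasible, minimize first $\rk u$ and then $\eu\alpha u$. Write $u=\sum_{j\in J}c_ju_j+c\delta$, where $c_j>0$, $\sum c_j=1$ and $c\ge0$. The functional $\psi$ is admissible.

\begin{lemma}\label{lem:tight}
We have $c=0$, and $U:=\bigoplus_{j\in J}U_j$ belongs to $\cW(\psi)$. In particular $\psi(u)=0$.
\end{lemma}

\begin{proof}
Since $\eu\delta\cdot\le0$ on $\cX$, the pair $(t,u-c\delta)$ is feasible. So $c=0$ by minimality.

Suppose that $U_j'\neq0$ for some $j\in J$, in the notation of \S\ref{sec:ss} with $\phi=\psi$. By \eqref{E:Uj}, $u_j-[U'_j]/N\in K$. Hence $u-\epsilon[U_j']\in K$ for small $\epsilon>0$. If $x\in\cX$ and $\psi(x)=0$, then $x$ is the class of an object of $\cW(\psi)$, and \eqref{E:HN} gives $\eu{U_j'}x\le0$. So $(t,u-\epsilon[U'_j])$ is feasible for small $\epsilon$. But either $\rk U'_j>0$, or $U'_j$ is torsion and $\eu\alpha{U'_j}>0$. Both cases contradict minimality.
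\end{proof}

The next inequality is the place where the special form \eqref{E:theta} of $\theta$ gives control over $u$.

\begin{lemma}\label{lem:key}
If $E$ is a non-zero quotient of $U$ with $\psi(E)=0$, then $\eu{\alpha-u}E>0$.
\end{lemma}

\begin{proof}
We have $0=\psi(E)=\eu E\beta+\eu{\alpha-u}E-\rk E-tA(E)$. By \eqref{E:Uj}, $\eu E\beta\le0$ and $A(E)>0$.
\end{proof}

\begin{lemma}\label{lem:acyclic}
Let $\phi$ be admissible, with $\phi(u)=0$ and $P^\phi\subset P^\psi$. Then $U\in\cW(\phi)$, and its distinct simple factors can be numbered $X_1,\dots,X_m$ so that
\[ \Ext(X_i,X_l)=0\qquad\text{for all }i\le l . \]
In particular the matrix $(\eu{X_i}{X_l})$ is unitriangular.
\end{lemma}

\begin{proof}
Each $\phi(u_j)$ is non-positive, so all of them vanish for $j\in J$. Thus $U\in\cW(\phi)$. Form the quiver with $\ext(X_i,X_l)$ arrows from $i$ to $l$. We must show that it has no oriented cycle, where a loop counts as a cycle. Suppose that it has one.

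Let $E$ be a quotient of $U$ in $\cW(\phi)$, with multiplicities $e_l$. If $g=\eu{X_i}E$ is positive, then $X_i^g$ embeds in $E$. The multiplicity of $X_i$ in $E/X_i^g$ is $\sum_l\ext(X_i,X_l)e_l$. So passing from $E$ to $E/X_i^g$ keeps the multiplicities along the cycle positive. Start with $E=U$ and repeat this step as long as possible. We reach a quotient $E\neq0$ with $\eu{X_i}E\le0$ for all $i$. The same inequality holds for any other simple object, since it has no map to $E$. Hence
\[ \eu FE\le0\qquad\text{for all }F\in\cW(\phi). \]

Now $u\in P^\phi$ is a convex combination of classes of quotients $E_a$ of $V$ in $\cW(\phi)$. Let $V''=V/V'$ be as in \S\ref{sec:ss}, and let $F_a$ be the kernel of $V''\to E_a$. Then $\alpha-[E_a]=[V']+[F_a]$. By \eqref{E:HN} and the inequality above, $\eu{\alpha-u}E\le0$. On the other hand $[E]$ lies in a multiple of $P^\phi$, so $\psi(E)=0$. This contradicts Lemma~\ref{lem:key}.
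\end{proof}

\subsection{The case $t_0=0$}
For each $t>0$ apply Lemma~\ref{lem:acyclic} with $\phi=\psi$. The optimal solution has the form $u(t)=\sum_im_i(t)[X_i]$ with $m_i(t)>0$, and $\psi(X_l)=0$ reads
\begin{equation}\label{E:system}
\sum_im_i(t)\eu{X_i}{X_l}=\theta(X_l)-tA(X_l).
\end{equation}
Each $[X_i]$ is a difference of two classes of quotients of $U$ on which $\psi$ vanishes. These classes lie in the bounded set $sN\conv(\cX)$. So the list of classes $[X_i]$ is constant along some sequence $t\to0$.

The system \eqref{E:system} is unitriangular with integer coefficients. Hence the $m_i(t)$ converge to integers along this sequence, and $u(t)$ converges to a point $u_0\in\Lambda$. Feasibility is a closed condition, so $(0,u_0)$ is feasible. The functionals $\theta_2=\eu{u_0}\cdot$ and $\theta_1=\theta-\theta_2$ are as required.

\subsection{The case $t_0>0$}
Take $t=t_0$, and keep the notation of \S\ref{sec:optimal}. Put $\theta^t=\theta-tA$. We first note that
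\begin{equation}\label{E:rankone}
\Lambda\cap\ker\theta^t\quad\text{has rank at most one.}
\end{equation}
Otherwise it would contain a non-zero element on which $\theta$ vanishes. Then $A$ would vanish on it too, but $A$ is injective on $\Lambda$.

Since $t$ is minimal, linear programming duality gives Lagrange multipliers satisfying
\begin{equation}\label{E:KKT}
\eu\cdot\gamma=\eu\cdot z+\sigma .
\end{equation}
Here:
\begin{itemize}
\item $\gamma\neq0$ is a non-negative combination of classes $x\in\cX$ with $\psi(x)=0$;
\item $z$ is a non-negative combination of classes of subsheaves $Z\subset Q$ with $\eu uZ=0$;
\item $\sigma$ is a functional whose maximum on $P$ is attained at $u$.
\end{itemize}
These conditions define a rational cone, so we may assume that $\gamma\in\Lambda$.

Write $\cW=\cW(\psi)$, and let $V''=V/V'$ be the largest quotient of $V$ in $\cW$. It is non-zero because $\gamma\neq0$.

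\begin{lemma}\label{lem:sigma}
We have $\sigma(u)=0$, so $\sigma\le0$ on $P$. If $B$ is a non-zero sheaf with $\theta^t(B)=0$, then $[B]$ is a positive multiple of $\gamma$, and $\theta(B)>0$.
\end{lemma}

\begin{proof}
Since $0\in P$, we have $\sigma(u)\ge0$. Suppose $\sigma(u)>0$. Among the quotients of $U$ in $\cW$ which maximize $\sigma$, choose one of minimal length and call it $E$. Then $E\neq0$, and $\sigma$ is positive on all non-zero subobjects of $E$ in $\cW$.

Write $u$ as a convex combination, with positive weights, of classes of quotients $E_a=V''/F_a$ in $\cW$. Each $[E_a]$ maximizes $\sigma$ on $P$. So $\sigma\le0$ on all quotients of $F_a$, and therefore $\Hom(F_a,E)=0$. Together with \eqref{E:HN} this gives $\eu{\alpha-u}E\le0$, which contradicts Lemma~\ref{lem:key}.

It follows that $\theta^t(\gamma)=\psi(\gamma)+\eu uz+\sigma(u)=0$. By \eqref{E:rankone}, $[B]$ is a multiple of $\gamma$. The multiple is positive because both are classes of non-zero sheaves, up to a positive factor. Finally $\theta(\gamma)=tA(\gamma)>0$.
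\end{proof}

Let $X_1,\dots,X_m$ be the simple factors of $U$ in $\cW$, numbered as in Lemma~\ref{lem:acyclic}. Let $\cS\subset\cW$ consist of the objects whose simple factors are among the $X_i$. The $X_i$ have an acyclic Ext-quiver, so $\cS$ is equivalent to the category of representations of that quiver. We need two properties of $\cS$:
\begin{enumerate}
\item[(S1)] If $I$ is injective in $\cS$, then $\Hom(I,Q)=0$.
\item[(S2)] If $\Pi$ is projective in $\cS$, and $Z$ is a sheaf with $\Ext(U,Z)=0$, then $\Ext(\Pi,Z)=0$.
\end{enumerate}
Both follow by induction on the length, using that every $X_i$ occurs in $U$. If $I\ne0$, there is a non-zero map $U\to I$. Its image has no maps to $Q$, and its cokernel is again injective. If $\Pi\neq0$, there is a non-zero map $\Pi\to U$. Its image has no extensions by $Z$, and its kernel is again projective.

We now produce an obstruction. There are two cases.

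\subsubsection{Suppose that $V''\notin\cS$}
Choose a minimal subobject $V_1\subset V''$ in $\cW$ with $V''/V_1\in\cS$. Let $X_0$ be a simple quotient of $V_1$. Then $X_0\notin\cS$. Put $B_0=X_0$, and define $B_i$ by the universal extension
\[ 0\to B_{i-1}\to B_i\to X_i^{\ext(X_i,B_{i-1})}\to0,\qquad1\le i\le m . \]
By the choice of numbering, $B=B_m$ satisfies
\begin{equation}\label{E:perp}
\Hom(F,B)=\Ext(F,B)=0\qquad\text{for all }F\in\cS .
\end{equation}
We have $B/X_0\in\cS$, so the only simple subobject of $B$ is $X_0$, and $\End B=\Hom(X_0,B)=\C$. Also $\Ext(\cS,B/X_0)=0$, so $B/X_0$ is injective in $\cS$. By \eqref{E:perp} we have $\theta^t(B)=\psi(B)+\eu uB=0$, and Lemma~\ref{lem:sigma} applies to $B$. Again by \eqref{E:perp}, the map $V_1\to X_0\subset B$ extends to $V''$. Hence $\Hom(V,B)\neq0$.

Suppose $\eu BB\le0$. Put $b=1$ and let $f:V\to B$ be non-zero. We have $\eu{X_0}B=\eu BB$, and $\eu{X'}B\le0$ for every other simple object $X'$ of $\cW$. Since $X_0$ is a factor of $V''$, we obtain from \eqref{E:HN}
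\[ \eu\alpha B\le\eu{V''}B\le\eu BB\le0 . \]
Now $\theta(B)>0$ forces $\eu B\beta>0$, so $\Hom(B,Q)\ne0$.

Suppose $\eu BB=1$. Put $b=\hom(V,B)$ and let $f:V\to B^b$ be the universal map. As $[B]$ is a positive multiple of $\gamma$, we have $\eu B\gamma>0$ and $\sigma(B)\le0$. So \eqref{E:KKT} gives $\eu Bz>0$. Thus $B$ has a non-zero map to a subsheaf of $Q$, and again $\Hom(B,Q)\neq0$.

In both cases $\eu\alpha B\le b\eu BB$, and therefore
\[ \eu B\beta+b\eu BB\ge\theta(B)+\rk B>\rk B . \]
It remains to show that the cokernel $C$ of $f$ has no maps to $Q$. The map $f$ factors through $V''$, so $C\in\cW$. The components of $f$ are linearly independent and $B$ is a brick, so $\Hom(C,B)=0$. If the image of $X_0^b$ in $C$ were non-zero, it would have a non-zero map to $X_0\subset B$. This map would extend to $C$ by \eqref{E:perp}. So the image is zero, and $C$ is a quotient of $(B/X_0)^b$. By (S1), $\Hom(C,Q)=0$. We have found an obstruction of type (L).

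\subsubsection{Suppose that $V''\in\cS$}
For any sheaf $Z$, the left exact functor $\Hom(\cdot,Z)$ on $\cS$ is represented by an object $Z^\flat\in\cS$ with a map $Z^\flat\to Z$. A projective resolution $0\to\Pi^1\to\Pi^0\to F\to0$ in $\cS$ gives an exact sequence
\begin{equation}\label{E:flat}
0\to\Ext(F,Z^\flat)\to\Ext(F,Z)\to\Ext(\Pi^0,Z).
\end{equation}
In particular $\eu F\beta\le\eu F{Q^\flat}$ for $F\in\cS$.

Let $\cS_0$ consist of the objects $F\in\cS$ with $\Hom(U,F)=\Ext(U,F)=0$. It is closed under kernels, cokernels and extensions, and $\theta^t$ vanishes on it. We have $\Hom(U,Q^\flat)=0$, so a subobject $F\subset Q^\flat$ lies in $\cS_0$ exactly when $\Ext(U,F)=0$. This property passes to quotients and extensions. Hence $Q^\flat$ has a largest subobject $Q_0\in\cS_0$, and $\Hom(F,Q^\flat/Q_0)=0$ for all $F\in\cS_0$.

\medskip
\emph{We claim that $Q_0\neq0$.} Suppose that $Q_0=0$. Let $Z\subset Q$ be one of the subsheaves occurring in $z$. From $\Hom(U,Z)=0$ and $\eu uZ=0$ we get $\Ext(U,Z)=0$. By (S2) and \eqref{E:flat}, $\Ext(F,Z)=\Ext(F,Z^\flat)$ for all $F\in\cS$. So $Z^\flat\subset Q^\flat$ lies in $\cS_0$. Then $Z^\flat=0$, and $\eu FZ=0$ for all $F\in\cS$.

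Let $M\subset\Lambda$ be the lattice spanned by the $X_i$. The assumption $V''\in\cS$ gives $\gamma\in M\otimes\R$. By \eqref{E:KKT} and the previous paragraph, $\sigma=\eu\cdot\gamma$ on $M$. In particular
\begin{equation}\label{E:neg}
\eu\gamma\gamma=\sigma(\gamma)\le0 .
\end{equation}

By Lemma~\ref{lem:sigma}, the functional $\phi=\psi+\sigma$ satisfies the hypotheses of Lemma~\ref{lem:acyclic}. Let $M^*$ be the lattice spanned by the simple factors of $U$ in $\cW(\phi)$. If $\phi$ vanishes on a quotient of $U$, then so do $\psi$ and $\sigma$, and that quotient lies in $\cS$. Hence $M^*\subset M$ and $\sigma|_{M^*}=0$. Moreover $u\in M^*\otimes\R$.

The Euler form has determinant $1$ on both $M$ and $M^*$. So $M=M^*\oplus M^\perp$, where $M^\perp=\{y\in M:\eu{M^*}y=0\}$, and the form has determinant $1$ on $M^\perp$. The functional $\theta^t=\psi+\eu u\cdot$ vanishes on $M^\perp$. By \eqref{E:rankone}, $M^\perp$ has rank at most one. Since $\eu{M^*}\gamma=\sigma(M^*)=0$, it is generated by a non-zero multiple of $\gamma$. Thus $\eu\gamma\gamma>0$. This contradicts \eqref{E:neg} and proves the claim.

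\medskip
Let $B\subset Q_0$ be a simple object of $\cS_0$. It is a brick, Lemma~\ref{lem:sigma} applies to it, and
\[ \eu B\beta\le\eu B{Q^\flat}\le\eu B{Q_0}. \]

Suppose $\eu BB\le0$, and put $b=1$. Then $\eu B{B'}\le0$ for every simple object $B'$ of $\cS_0$. So $\eu B\beta\le\eu BB\le0$, and $\theta(B)>0$ forces $\eu\alpha B>0$. Hence $\Hom(V,B)\neq0$.

Suppose $\eu BB=1$, and put $b=\hom(B,Q_0)$. Then $B^b\subset Q_0$ and $\eu B\beta\le b$. Since $\eu\gamma B>0$, some quotient of $V$ has a non-zero map to $B$. Hence again $\Hom(V,B)\neq0$.

In both cases $\eu\alpha B+b\eu BB\ge\theta(B)+\rk B>\rk B$. By \eqref{E:HN}, the composition $B^b\subset Q^\flat\to Q$ induces an injection
\[ \Hom(V,B^b)=\Hom(V'',B^b)\subset\Hom(V'',Q^\flat)=\Hom(V'',Q)\subset\Hom(V,Q). \]
We have found an obstruction of type (R). This completes the proof of Theorem~\ref{thm:dichotomy}.\qed

\section{Horn inequalities}
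\subsection{The general criterion}
We can now prove Theorem~\ref{thm:main-intro}, in a slightly stronger form.

\begin{thm}\label{thm:main}
The following are equivalent:
\begin{enumerate}
\item[(a)] $C_{\lambda,\mu}^{\nu,d}\neq0$.
\item[(b)] $H^0(Y,(\omega_Y\otimes H)^m)\neq0$ for some $m\ge1$.
\item[(c)] Conditions {\rm(H1)} and {\rm(H2)} hold.
\item[(d)] Condition {\rm(H1)} holds, and $\theta$ is a sum of integral elements of $\cC_\alpha$ and $\cC_\beta$.
\end{enumerate}
\end{thm}

\begin{proof}
Recall that (H1) is equivalent to $Y\neq\emptyset$. Theorem~\ref{thm:adjoint} shows that (a) implies (b). Proposition~\ref{prop:obs} and Theorem~\ref{thm:dichotomy} show that (b) implies (d).

Assume (d). By Proposition~\ref{prop:sections}, the bundle $\omega_Y\otimes H=\cL(\theta_1)\otimes\cL(\theta_2)$ has a non-zero section, and (a) follows from Theorem~\ref{thm:adjoint}. Also (c) follows from Lemma~\ref{lem:farkas}.

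Finally assume (c). The cones $\cC_\alpha$ and $\cC_\beta$ are rational, so some positive multiple of $\theta$ is a sum of integral elements of them. Proposition~\ref{prop:sections} then gives (b).
\end{proof}

\subsection{Explicit inequalities}\label{sec:explicit}
We prove Theorem~\ref{thm:strict}. A very general bundle $V$ of class $\alpha$ is a trivial bundle with three very general complete flags. Call a locally free quotient $E=V/V'$ {\bf isolated} if $\Hom(V',E)=0$. The Quot scheme which contains such a quotient is smooth of pure dimension, so it is finite, and $\eu{V'}E=0$. As in Lemma~\ref{lem:GW}, its points are the curves counted by a Gromov--Witten invariant of a Grassmannian of subspaces of $\C^k$. Conversely, every non-zero invariant arises in this way.

It follows that the classes of the kernels of rank $r\geq1$ of isolated quotients are
\[ (r,-D,(1_{I^j})),\qquad(I^1,I^2,I^3,D)\in\cH_r . \]
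Applying this to the dual of $V$, we see that the isolated quotients of rank $r\geq1$ have the classes $(r,D,(1_{k+1-I^j}))$, for the same index set. An isolated quotient $E$ of rank $r$ satisfies $\eu\alpha E=\eu EE=r-\binom r2$. By \eqref{E:xbeta} we can therefore restate the inequalities:
\begin{itemize}
\item \eqref{E:horn1} says that $\eu{V'}\beta\ge0$ for all isolated quotients $V/V'$;
\item \eqref{E:horn2} says that $\theta(E)\le0$ for all isolated quotients $E$.
\end{itemize}

\begin{lemma}\label{lem:isolated}
Let $\phi$ be a functional which is non-positive on simple sheaves. Then the maximum of $\phi$ over the quotients of $V$ is attained at an isolated quotient.
\end{lemma}

\begin{proof}
The maximum exists because $\phi(\delta)\le0$. Choose a maximizer $E=V/V'$ of least rank, and then with $\eu\alpha E$ least. The functional $\phi$ is positive on all non-zero subsheaves of $E$, and non-positive on all quotients of $V'$. So $E$ has no torsion and $\Hom(V',E)=0$.
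\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:strict}]
By \eqref{E:simples}, Lemma~\ref{lem:isolated} applies to $\eu\cdot\beta$. So \eqref{E:horn1} is equivalent to (H1), and in particular it is necessary.

Suppose that $C_{\lambda,\mu}^{\nu,d}\neq0$ and that \eqref{E:horn2} fails. At a very general point of $Y$, the bundle $V$ then has an isolated quotient $E$ with $\theta(E)>0$. Being a point of a finite Quot scheme of $V$, the bundle $E$ is very general in its class. Its three flags are complete. After a shift of indices it is a trivial bundle with three general complete flags, so it is a brick. Moreover
\[ \eu E\beta+\eu EE=\theta(E)+\rk E>\rk E, \]
which gives $\eu E\beta>0$ and $\Hom(E,Q)\ne0$. The surjection $V\to E$ is thus an obstruction of type (L). This contradicts Theorem~\ref{thm:adjoint} and Proposition~\ref{prop:obs}.

Conversely, suppose that the three sequences are strictly decreasing. Then $\theta(S^j_i)=1-\beta^j_{i+1}\le0$, and Lemma~\ref{lem:isolated} applies to $\theta$. So \eqref{E:horn2} implies that $\theta\le0$ on all quotient classes of $\alpha$. This gives (H2), and Theorem~\ref{thm:main} finishes the proof.
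\end{proof}

\section{Other consequences}
\subsection{The support of a product}\label{sec:gaps}
\begin{proof}[Proof of Corollary~\ref{cor:gaps}]
Any two comparable loops are joined by a chain in which each step removes one corner. Such a step replaces $\beta$ by $\beta^-=\beta-S^3_i$, for an index $i$ with $\beta^3_i\ge1$. In particular $\beta^-$ is a subclass of $\beta$. By \eqref{E:simples}, $\eu x{\beta^-}\le\eu x\beta$ for every class $x$ of a bundle.

So (H1) for $\beta^-$ implies (H1) for $\beta$. Subclasses of $\beta^-$ are subclasses of $\beta$, and their sums are classes of bundles. So (H2) for $\beta$ implies (H2) for $\beta^-$. The loop $\nu[d]$ therefore inherits (H1) from $\nu'[d']$ and (H2) from $\nu''[d'']$. Now apply Theorem~\ref{thm:main}.
\end{proof}

\subsection{A polynomial time algorithm}\label{sec:P}
We use the following consequence of known results. Similar linear programs appear in \cite{DW,VW}.

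\begin{lemma}\label{lem:LP}
Let $\Gamma$ be an acyclic quiver and $a$ a dimension vector. Consider the cone of functionals which are non-positive on all quotients of a general representation of dimension $a$. It is a linear projection of a polyhedral cone whose inequalities can be written down in time polynomial in the size of $\Gamma$ and in $\sum_va_v$. The same holds with subrepresentations in place of quotients.
\end{lemma}

\begin{proof}
Add a vertex $\infty$ of dimension $1$, with $a_v$ arrows from each vertex $v$ to $\infty$. In a general representation of the new quiver, every non-zero subrepresentation is non-zero at $\infty$. So its proper quotients are exactly the quotients of the original representation. Thus $\phi$ lies in our cone if and only if a general representation is semistable for the weight $(\phi,-\phi(a))$.

Let $\phi$ be rational. By King's theorem \cite{King}, this condition means that a positive multiple of the weight, with the appropriate sign convention, is carried by a non-zero semi-invariant. By the Cauchy formula, such a semi-invariant exists exactly when one can attach a partition to each arrow so that, at each vertex, the tensor product of the corresponding representations contains the prescribed power of the determinant. Each vertex condition is a chain of non-vanishing conditions for Littlewood--Richardson coefficients, which we express by hives \cite{KT}. Altogether we obtain polynomially many homogeneous linear conditions with small integer coefficients. Because multiples are allowed, it suffices to solve them over the rationals. The statement for subrepresentations follows by duality.
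\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:P}]
We have $d=0$, and we must test (H1) and (H2).

Here $Y$ is the variety of subrepresentations of a general representation of a star-shaped quiver. The quiver has three arms of length $k$, and the representation is $\C^n$ with three partial flags. By \cite[Thm.~5.4]{Sch}, $Y$ is non-empty exactly when a certain explicit functional is non-negative on all subrepresentations of a general representation of dimension $(k;1,\dots,k;1,\dots,k;1,\dots,k)$. By Lemma~\ref{lem:LP} this is a linear program of polynomial size.

For (H2), note that $\lambda^j_k\geq0$ for all $j$, so $\beta$ has degree $-c\le0$. The bundle on $\bP^1$ which underlies a general $Q$ is balanced, hence a sum of line bundles of non-positive degree. So all subclasses of $\beta$ have degree at most $0$. All quotient classes of $\alpha$ have degree at least $0$, because $V$ is trivial on $\bP^1$. Only summands of degree $0$ can therefore occur in (H2).

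Let $\Gamma$ be the star-shaped quiver with three arms of length $k-1$. Classes of degree $0$ are identified with dimension vectors of $\Gamma$, by taking partial sums of the flag types. The quotients of $V$ of degree $0$ correspond to the quotients of the representation $H^0(V)$, with its three general complete flags. The subsheaves of $Q$ of degree $0$ correspond to the subrepresentations of $H^0(Q)$, with its three induced flags. This last space has dimension $\max(0,\ell-c)$. Its flags are general, and their steps have dimensions $\max(0,\beta^j_1+\dots+\beta^j_i-c)$.

By the Farkas lemma, (H2) says that the restriction of $\theta$ to degree $0$ lies in the sum of the two cones which Lemma~\ref{lem:LP} attaches to these representations. This is again a linear program of size polynomial in $n$. Both programs can be solved in polynomial time, and Theorem~\ref{thm:main} completes the proof.
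\end{proof}

\end{document}
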